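\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,cite,hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\dv}{\operatorname{div}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\pa}{\partial}
\newcommand{\bt}{\bar\tau}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title[Failure of the energy equality]{Failure of the energy equality in unforced compressible viscous fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the energy equality can fail for finite-energy weak solutions of the three-dimensional compressible Navier--Stokes equations with constant viscosities, no-slip walls and no external force. The pressure is any smooth increasing law with a sufficiently weak power singularity at a maximal density, for instance $\rho^\gamma(1-\rho/\bar\rho)^{-\beta}$ with $\beta>0$ small. The solutions have bounded density and Lipschitz initial velocity. They lose almost all of their kinetic energy at a single point of space-time, where a cavity collapses, and they lie just below the Onsager threshold.
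\end{abstract}

\maketitle

\section{Introduction}

A viscous fluid left to itself in a closed container is expected to lose mechanical energy only through viscous friction. It is an old question whether the weak solutions of the Navier--Stokes equations behave in this way. We study it for the barotropic compressible system
\be\label{ns}
\left\{\begin{aligned}
&\rho_t+\dv(\rho u)=0,\\
&(\rho u)_t+\dv(\rho u\otimes u)+\nabla p(\rho)-\mu\Delta u-(\mu+\lambda)\nabla\dv u=0
\end{aligned}\right.
\ee
in a bounded domain $\Omega\subset\mathbb R^3$. Here $\rho$ is the density, $u$ is the velocity, and the constants $\mu,\lambda$ satisfy $\mu>0$ and $\lambda+\frac23\mu\ge0$. The boundary and initial conditions are
\be\label{bc}
u|_{\pa\Omega}=0,\qquad (\rho,\rho u)|_{t=0}=(\rho_0,\rho_0u_0).
\ee

The most studied pressure is $\rho^\gamma$. If the volume of the molecules is taken into account, the pressure becomes infinite at a maximal density $\bar\rho$. We consider laws of this second kind:
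\be\label{law}
\begin{gathered}
p\in C([0,\bar\rho)),\qquad p(0)=0,\qquad p'>0\ \text{ on }(0,\bar\rho),\\
(\bar\rho-\rho)^\beta p(\rho)\ \text{ is smooth and positive on }(0,\bar\rho].
\end{gathered}
\ee
For $0<\beta<1$ the potential $\Phi(\rho)=\rho\int_{\bar\rho/2}^\rho p(z)z^{-2}dz$ is continuous on $[0,\bar\rho]$. Put
\[
\mathcal E(t)=\int_\Omega\Big(\frac12\rho|u|^2+\Phi(\rho)\Big)dx,\qquad
\mathcal D(t)=\int_0^t\!\!\int_\Omega\big(\mu|\nabla u|^2+(\mu+\lambda)(\dv u)^2\big).
\]
Regular solutions satisfy the energy equality
\be\label{ee}
\mathcal E(t)+\mathcal D(t)=\mathcal E(0).
\ee
The existence theory of Lions \cite{PLL} and Feireisl--Novotn\'y--Petzeltov\'a \cite{FNP}, and its extension to singular pressures \cite{FZ,FLM}, give only an inequality.

\begin{definition}\label{defi}
A pair $(\rho,u)$ is a weak solution of \eqref{ns}--\eqref{bc} on $[0,T']$ if
\begin{itemize}
\item $0\le\rho<\bar\rho$ almost everywhere in space-time, $p(\rho)\in L^1_{t,x}$, $\rho|u|^2\in L^\infty_tL^1_x$, $u\in L^2(0,T';H^1_0(\Omega))$, and \eqref{ns}--\eqref{bc} hold in $\mathcal D'([0,T')\times\Omega)$;
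\item the continuity equation holds in the renormalized sense;
\item $\mathcal E(t)+\mathcal D(t)\le\mathcal E(0)$ for $0\le t\le T'$.
\end{itemize}
\end{definition}

Most of what is known about \eqref{ee} consists of sufficient conditions. For incompressible flows these go back to J.-L. Lions \cite{JLL} and Shinbrot \cite{Sh}, and they include the Onsager-critical condition $u\in L^3_tB^{1/3}_{3,\infty}$ of \cite{CCFS}. For compressible flows, Yu \cite{Yu} treated periodic solutions with bounded density and $\sqrt\rho\in L^\infty_tH^1_x$. Chen, Liang, Wang and Xu \cite{CLWX} proved \eqref{ee} in bounded domains under the same assumptions on the density and $u\in L^4_tL^6_x$. Their stated motivation is to rule out anomalous dissipation. Other criteria were found in \cite{NNT,YWW}, and the Shinbrot range was reached in \cite{CZZZ}. These results do not tell us whether any additional hypothesis is needed.

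The examples in the opposite direction that we know of drop one of the features of the problem. Convex integration gives unforced solutions with wild energy behavior, both for incompressible \cite{BV} and for compressible \cite{HZ} viscous flows, but not in the class of Definition \ref{defi}. The incompressible solutions of \cite{CL,CP} are driven by singular external forces. Luo and Yang \cite{LY} recently constructed unforced flows which lose energy when a toroidal cavity collapses, for the incompressible Euler equations with a free boundary.

In this paper we show that \eqref{ee} is false in general for the unforced system \eqref{ns}--\eqref{law} when $\beta$ is small. To our knowledge this is the first example of a finite-energy weak solution of an unforced Navier--Stokes system with constant positive viscosity for which the energy inequality is strict.

\subsection{Methodology}

The mechanism is classical. Rayleigh \cite{Ray} found that an empty spherical cavity in an ideal incompressible liquid closes at the rate $(T-t)^{2/5}$, while the kinetic energy gathers at the center. Zababakhin \cite{Za1,Za2} showed that viscosity does not prevent this if the Reynolds number is large. In both cases the problem is an ordinary differential equation. Compressibility changes the picture: for a polytropic law the collapse is expected to follow Hunter's similarity solution \cite{Hu}, which concentrates no energy. Our task is to show that Rayleigh's scenario survives in \eqref{ns}--\eqref{law}, and to continue the solution beyond it.

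\medskip
\noindent{\it Three layers.} The data consist of a small cavity, a shell with density close to $\bar\rho$, and an outer region with density close to $\bar\rho/2$. We call the last two the liquid and the gas, although they obey the same law.

\medskip
\noindent{\it Pressure from the gas.} The outer edge of the liquid decelerates at the rate $(T-t)^{-4/5}$. This creates a viscous layer in the gas, which presses on the liquid with a stress of order $|T-t|^{-3/10}$, before and after $T$. The whole liquid is therefore under high pressure, and its compressibility is a high power of $|T-t|$.

\medskip
\noindent{\it Damping of sound.} The main difficulty is that the compression amplifies sound waves at a rate of order $\beta^{-1}(T-t)^{-1}$. This is enough to cancel the gain from the small compressibility. However, the sound speed has a single maximum in the liquid, so the waves are refracted towards its two edges, where viscosity absorbs them. We prove this with a multiplier of Morawetz type \cite{Mo}, two localized virial identities, and a weighted version of Hoff's estimate for the acceleration \cite{Ho}. The rate of amplification drops to $\beta^{-7/8}(T-t)^{-1}$, which suffices.

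\medskip
\noindent{\it Continuation.} At time $T$ the density equals $\bar\rho$ on a whole ball, and no existence theorem applies. We show that the stress from the gas decreases after $T$. The term which amplified the sound then damps it, and this gives uniform bounds for a family of approximate continuations.

\subsection{Main results}

\begin{theorem}\label{main}
There is an absolute constant $\beta_0\in(0,1)$ with the following property. Let $\Omega$ be a ball centered at the origin, let $\mu>0$ and $\lambda+\frac23\mu\ge0$, let $p$ satisfy \eqref{law} with $0<\beta\le\beta_0$, and let $0<\vartheta<1$. Then there are times $0<T<T'$, spherically symmetric data with $\rho_0$ piecewise smooth, $\sup\rho_0<\bar\rho$ and $u_0$ Lipschitz, and a weak solution on $[0,T']$ such that
\be\label{loss}
\mathcal E(t)+\mathcal D(t)=
\begin{cases}\mathcal E(0),&0\le t<T,\\ \mathcal E(0)-\mathsf e,&T\le t\le T',\end{cases}
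\qquad \mathsf e\ge\vartheta\int_\Omega\frac12\rho_0|u_0|^2dx>0.
\ee
For $t<T$ the vacuum is a ball whose radius is asymptotic to a positive multiple of $(T-t)^{2/5}$, and
\be\label{atom}
\tfrac12\rho|u|^2(t)\,dx\ \rightharpoonup\ \tfrac12\rho|u|^2(T)\,dx+\mathsf e\,\delta_{x=0}\qquad\text{as }t\uparrow T.
\ee
Moreover, for $2\le q\le\infty$ and $0<\sigma<1$,
\be\label{rates}
\|u(t)\|_{L^q}=O\big(|T-t|^{\frac6{5q}-\frac35}\big),\qquad
\|u(t)\|_{B^\sigma_{3,\infty}}=O\big(|T-t|^{-\frac{1+2\sigma}5}\big).
\ee
\end{theorem}

\begin{remark}
The theorem covers $p=\rho^\gamma(1-\rho/\bar\rho)^{-\beta}$ for every $\gamma\ge1$ and every $\bar\rho$. It also covers laws which coincide with $\rho^\gamma$ on any prescribed bounded interval. There is no restriction on the size of the viscosities or of the ball.
\end{remark}

\begin{remark}
By \eqref{rates}, $u\in L^3_tB^\sigma_{3,\infty}$ for every $\sigma<\frac13$, and $u\in L^{3,\infty}_tB^{1/3}_{3,\infty}$. So the solution misses the class of \cite{CCFS} by at most a logarithm in time. Also $u\in L^{q_1}_tL^q_x$ whenever $q\geq2$ and $\frac5{q_1}+\frac6q>3$. The limiting line is the one which appears in the incompressible criteria of \cite{LS} for a point singularity.
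\end{remark}

\begin{remark}
The theorem does not decide the case $p=\rho^\gamma$. Nor does it reach the range $\beta>\frac52$, in which weak solutions are known to exist globally for all data \cite{FLM}. Our solution is constructed only for a short time after $T$, and we do not claim that it is unique.
\end{remark}

Section \ref{sec2} contains the Lagrangian formulation and the estimates in the gas. Theorem \ref{main} is proved in Section \ref{sec3}. The initial data are constructed in the Appendix.

\section{Preliminaries}\label{sec2}

\subsection{Lagrangian formulation}

A change of units preserves \eqref{law}, so we assume that $\bar\rho=1$, $2\mu+\lambda=1$ and $\Omega=\{|x|^3<9\}$. A radial velocity is a gradient. Hence the momentum equation reads
\[
\rho(u_t+u\cdot\nabla u)+\nabla P=0,\qquad P=p-\dv u.
\]
Let $r(m,t)$ be the radius of the sphere enclosing the mass $4\pi m$, and put
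\[
V=\frac{r^3}3,\qquad v=V_m=\frac1\rho,\qquad Q=V_t,\qquad \theta=\frac{v_t}v=\dv u,\qquad \al=r^{-4}.
\]
Then \eqref{ns} becomes
\be\label{lag}
\mathcal A[V]:=\al\Big(V_{tt}-\frac{2V_t^2}{3V}\Big)=-P_m,\qquad P=p-\theta .
\ee
Differentiating the second equation in $t$ and using the first, we get
\be\label{Peq}
P_t=\frac{r^4}vP_{mm}+4rP_m+\Sigma,\qquad
\Sigma=p_t+\Big(\theta-\frac{2Q}{3V}\Big)^2+2\Big(\frac Q{3V}\Big)^2 .
\ee

The liquid occupies $I=[m_0,1]$ and the gas occupies $J=[1,2]$. We require that $V$ and $P$ be continuous at $m=1$, and that $V(2,t)=3$. At the inner end there is either a cavity or a small solid core:
\[
\text{(C)}\quad m_0=0,\ \ P(0,t)=-\frac{Q(0,t)}{V(0,t)};\qquad\qquad
\text{(S)}\quad m_0=\de>0,\ \ V(\de,t)=\de .
\]
In case (C) we write $R(t)=r(0,t)$, and set $\rho=0$ and $u=\dot Rx/R$ for $|x|<R$. The boundary condition then says that $P$ is continuous across $|x|=R$. Case (S) is only used as an approximation after the collapse.

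A solution is called \emph{smooth} if $V$ is smooth on $I\times[0,t_1]$ and on $J\times[0,t_1]$, with $V>0$ and $v>1$. Note that $V\ge m$, and that $P_m$ is continuous at $m=1$ by \eqref{lag}.

Let $X_0,X_1,X_2,\dots$ be the values of $Q,P,Q_t,P_t,Q_{tt},\dots$ at $t=0$, computed from the data $(V,Q)$ by means of \eqref{lag}. Then $X_j$ is a nonzero multiple of $\pa_m^jQ$, plus terms which contain only lower derivatives of $Q$ and derivatives of $V$. The data are \emph{compatible} if they satisfy all time derivatives of the boundary and interface conditions. We say that a condition has order $j$ if $X_j$ is the last quantity that it involves.

\begin{lemma}\label{local}
Compatible data which are smooth on $I$ and on $J$, with $V>0$ and $v>1$, give a smooth solution for a short time. It can be continued as long as $V$ stays away from zero, $v$ stays in a compact subset of $(1,\infty)$, and $P$ stays bounded.
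\end{lemma}

\begin{proof}
This is the usual one-dimensional argument; see \cite{AKM}. Given $\tilde Q$, compute $\tilde V,\tilde v,\tilde\al,\tilde p$ from it and solve the linear parabolic problem
\[
\int\tilde\al Q_t\varphi+\int\frac{Q_m\varphi_m}{\tilde v}+\frac{Q\varphi}{\tilde V}\Big|_{m_0}
=\int\tilde p\,\varphi_m+\int\frac{2\tilde\al\tilde Q^2}{3\tilde V}\varphi .
\]
Here $Q,\varphi\in H^1(m_0,2)$ vanish at the solid walls. Testing with $Q_t$ bounds $Q$ in $L^\infty_tH^1\cap H^1_tL^2$. Hence $\tilde p-Q_m/\tilde v$ is bounded in $L^\infty_tL^2\cap L^2_tH^1\subset L^4_tL^\infty$. For a short time, therefore, $\tilde Q\mapsto Q$ preserves a ball of $L^\infty_tH^1\cap L^4_tW^{1,\infty}$. The energy estimate for differences shows that it is a contraction in $L^2_tH^1$. The time depends only on the stated bounds.

The time-differentiated equations are linear in the highest derivative, with the same principal part. By compatibility, the same estimates apply successively to all $\pa_t^jQ$. Regularity in $m$ then follows from $P_m=-\mathcal A[V]$ and the ordinary differential equation $v_t=v(p-P)$.
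\end{proof}

\subsection{Conventions}

We put
\[
s=1/\beta,\qquad N=s^{9/10},\qquad
\tau=R(t)^{5/2}\ \text{ in case (C)},\qquad \tau=t+\de\ \text{ in case (S)}.
\]
The number $s$ is larger than an absolute constant, which defines $\beta_0$. The letters $C,c$, and the constants implicit in $\asymp$, are absolute. In particular they do not depend on $s$. The letters $C',c'$ may depend on the law $p$, and in case (S) also on the solution already built in case (C). They never depend on $\de$. We always work where $\tau\le\bt$, and $\bt$ is chosen last, separately in the two cases. Thus $C'\le\tau^{-1}$.

A quantity is \emph{moderate} if it is bounded by $\tau^{-C}$. It is \emph{negligible} if it is bounded by $\tau^{s/8-CN}$, and $\ep$ stands for any bound of this form. Only finitely many exponents $C$ occur, and $C\ll N\ll s$.

Write the pressure law as $v=\mathsf v(p)$, and let $\ka(p)=-\mathsf v'(p)>0$ be the compressibility. By \eqref{law}, $\mathsf v-1$ is a smooth function of $p^{-s}$ with a simple zero at the origin. So for large $p$ and $j\le4$,
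\be\label{kappa}
\mathsf v-1\le C'p^{-s},\quad \ka\le C'p^{-s-1},\quad |\ka^{(j)}|\le C'\ka,\quad s\le-\frac{p\ka'}{\ka}\le s+2 .
\ee
With $k=\ka/v$ we have $P=p+kp_t$, and consequently
\be\label{relax}
\begin{gathered}
P_t=p_t+(kp_t)_t,\qquad P_m=p_m+(kp_m)_t,\\
P_{tt}=kp_{ttt}+(1+3k_t)p_{tt}+k''(p)\,p_t^3 .
\end{gathered}
\ee
Bounds for $P$ will be transferred to $p$ by the following observation.

\begin{lemma}\label{ode}
Let $k\dot f+(1+e)f=h$, where $k>0$ and $e$ are negligible. If $|h|\le B$, $|f(0)|\le2B(0)$ and $\dot B/B$ is moderate, then $|f|\le2B$.
\end{lemma}

\begin{proof}
The functions $2B$ and $-2B$ are a supersolution and a subsolution.
\end{proof}

\subsection{Estimates in the gas}

On $J$ we write
\[
y=m-1,\qquad d=y+\sqrt\tau,\qquad g(t)=-P_m(1,t),
\]
and we let $c_0$ be the value of the pressure at $v=2$. Assume that $\frac12\le|\dot\tau|\le2$. Then $d$ varies by a bounded factor on a backward parabolic cylinder of radius $d/10$. Given a point of $J\times[0,t_1]$, restrict a function $f$ to the backward cylinder of radius $d/40$ at that point, rescale to unit size, and multiply the $C^{5/2,5/4}$ norm by $d^{3/5}$. We denote the supremum over all points by $\|f\|_*$. For functions of $m$ at a fixed time we use the $C^{5/2}$ norm in the same way.

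Let $t_*\in\{0,t_1\}$ be the time at which $\tau$ is smallest, and let $\nu_*=(r^4/v)(1,t_*)$. Let $\mathsf K$ be the Neumann heat kernel of $\nu_*\pa_y^2$ on $[0,1]$, and put
\be\label{duh}
P^0(y,t)=\int_0^1\mathsf K(y,y',t)P(1+y',0)\,dy'+\nu_*\int_0^t\mathsf K(y,0,t-t')g(t')\,dt' .
\ee
When $\nu_*\asymp1$ and $0<h\le1$, the method of images gives
\be\label{ker}
\begin{gathered}
ch^{-1/2}e^{-C|y-y'|^2/h}\le\mathsf K(y,y',h)\le Ch^{-1/2}e^{-c|y-y'|^2/h},\\
\mathsf K(y,0,h)=\mathsf K(0,y,h)=(\pi\nu_*h)^{-1/2}e^{-y^2/(4\nu_*h)}+O(1).
\end{gathered}
\ee

\begin{lemma}\label{gas}
Consider a smooth solution with $\frac12\le|\dot\tau|\le2$. Suppose that
\be\label{gasdata}
|v-2|+|v_m|\le\tfrac14\quad\text{and}\quad\|P-c_0\|_*\le A\qquad\text{on $J$ at }t=0,
\ee
and that $|g|+\tau|\dot g|\le A\tau^{-4/5}$. If $\bt$ is small, depending on $A$ and $p$, then $v$ and $v_m$ stay within $\frac1{20}$ of their initial values on $J$, and
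\[
\|P\|_*\le C(A,p),\qquad |P-P^0|\le1,\qquad |P(1,t)|+\tau|P_t(1,t)|\le C(A)\tau^{-3/10}.
\]
The last constant does not depend on $p$.
\end{lemma}

\begin{proof}
In this proof $C'$ may depend on $A$. As long as $|v-2|\le\frac12$, we have $\nu_*\asymp1$, and \eqref{duh}--\eqref{ker} give
\[
|P^0-c_0|\le CA\big(y+\sqrt{\tau(0)+t}\big)^{-3/5}
+CA\int_0^t\frac{\tau(t')^{-4/5}\,dt'}{(t-t'+y^2)^{1/2}}\le C_0Ad^{-3/5},
\]
whether $\tau$ increases or decreases. By continuity in $t_1$ it suffices to prove the lemma under the additional assumptions
\[
|P-c_0|\le(C_0A+2)d^{-3/5},\qquad |v-2|+|v_m|\le\tfrac12,
\]
because the conclusion improves both of them.

These assumptions give $|\theta|\le C'd^{-3/5}$. Hence $|Q|\le C'$ and $|\Sigma|\le C'd^{-6/5}$. Rescale \eqref{Peq} on a cylinder of radius $d/10$, and multiply $P$ by $d^{3/5}$. The equation is uniformly parabolic with Lipschitz coefficients. The Neumann data ($-g$ at $m=1$, zero at $m=2$) are bounded in $C^1$, and the initial data are bounded in $C^{5/2}$.

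We use the local estimates of \cite[Chapter IV]{LSU}: for such an equation and such data, a bounded solution is bounded on a smaller cylinder in every $W^{2,1}_q$, $q<\infty$, if the source is bounded, and in $C^{5/2,5/4}$ if the source is bounded in $C^{1/2,1/4}$. The first estimate controls the rescaled $P$ in $C^{1/2,1/4}$ and gives $|P_m|+|Q_t|\le C'd^{-8/5}$. Now $\Sigma$ is a quadratic polynomial in $P$ whose coefficients are smooth in $(v,Q,V)$. So the rescaled source has $C^{1/2,1/4}$ norm at most $C'd^{7/5}$, and the second estimate gives $\|P\|_*\le C'$. At $y=0$ we have $d=\sqrt\tau$. There the rescaled source and the number $d^{3/5}c_0$ are at most one, and the rescaled coefficients obey absolute bounds. This gives the constant $C(A)$.

Since $|t-t_*|\le2\tau$, we have $|r^4/v-\nu_*|\le C'(y+\tau^{7/10})\le C'd$. Therefore
\[
|P_t-\nu_*P_{mm}|\le C'd^{-8/5}\le C'\tau^{-4/5}.
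\]
The maximum principle yields $|P-P^0|\le C'\bt^{1/5}\le1$. Finally, integrating $(\log v)_t=\theta$ and $(\log v)_{mt}=p_m-P_m$ shows that $v$ and $v_m$ change by at most $C'\bt^{1/5}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec3}

The sound waves will be measured by the energy of the third time derivatives. Put
\[
W=Q_{tt},\quad w=Q_{ttt},\quad Y=p_{ttt},\quad \Pi=P_{ttt},\quad z=\ka Y,\quad \zeta=Y-\Pi=\pa_t^4\log v,
\]
\[
E=\frac12\int_{m_0}^2(\al w^2+\ka Y^2)\,dm,\qquad D=\int_{m_0}^2\frac{w_m^2}v\,dm+\frac{w^2}V\Big|_{m_0}.
\]
In both cases we use the following bootstrap hypotheses on $[0,t_1]$:
\be\label{H}
\left\{\begin{aligned}
&\tfrac12\le|\dot\tau|\le2,\qquad E\le\tau^{-N},\\
&p\ge\tau^{-1/4},\qquad |p_t|\le\tau^{-3},\qquad |p_{tt}|\le r^{-1/2}\tau^{-N}&&\text{on }I,\\
&|v-2|\le\tfrac12,\qquad |P|+\tau|P_t|\le\tau^{-1/2}&&\text{on }J.
\end{aligned}\right.
\ee

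\subsection{Step 1: A priori estimates}

In this step we consider a smooth solution which satisfies \eqref{H}, with $p_{tt}(\cdot,0)$ moderate on $I$, and with $\dot\tau<0$ in case (C).

By \eqref{kappa}, $\ka\le\tau^{s/4}$ on $I$. Hence $v-1$, $v_t$ and $r^{1/2}v_{tt}$ are negligible on $I$, while $z$ and
\be\label{v3}
W_m=v_{ttt}=-z-3\ka'p_tp_{tt}-\ka''p_t^3
\ee
are negligible in $L^2(I)$. So the function $U=\int_{m_0}^m(v-1)\,dm'$ satisfies
\be\label{U}
|U|+|U_t|\le\ep V,\qquad |U_{tt}|\le\ep V^{5/6},\qquad |U_{ttt}|\le\ep V^{1/2}\qquad\text{on }I.
\ee
This says that the liquid is almost incompressible.

\begin{lemma}\label{rigid}
In case {\rm(S)}, $|P_m|\le\ep m^{-1/2}$ and $|P_{mt}|\le\ep m^{-5/6}$ on $I$.

In case {\rm(C)}, let $Q_0=Q(0,t)$, $r_1=r(1,t)$, $\xi=3m/R^3$ and $K=\frac12Q_0^2(R^{-1}-r_1^{-1})$. Then
\be\label{ray}
\begin{gathered}
\dot Q_0=\frac{Q_0^2}{2R^3}\big(1+O(\tau^{1/5})\big)\asymp\tau^{-4/5},\qquad |\dot K|\le C\tau^{-4/5},\\
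P(0,t)\asymp\tau^{-1},\qquad |P_t(0,t)|\le C\tau^{-2},
\end{gathered}
\ee
and on $I$,
\be\label{Pm}
-P_m=\frac{\dot Q_0}{r^4}\,\frac{\xi-3+O(\tau^{1/5})}{\xi+1},\qquad |P_{mt}|\le\frac{C\tau^{-9/5}}{r^4}.
\ee

In both cases,
\be\label{Vj}
|V_t|\le CV/\tau,\qquad |V_{tt}|\le\tau^{-C}V^{5/6},\qquad |V_{ttt}|\le\tau^{-C}V^{1/2}\qquad\text{on }I.
\ee
\end{lemma}

\begin{proof}
In case (S) we have $V=m+U$, and the claims follow from \eqref{lag} and \eqref{U}.

In case (C) we have $V=R^3/3+m+U$, and $1/V$ is moderate. Also $Q_0=\frac25\dot\tau\tau^{1/5}$ and $P(0,t)=-3Q_0/R^3=-\frac65\dot\tau/\tau$. By \eqref{lag} and \eqref{U},
\begin{align}
-P_m&=\frac{\dot Q_0}{r^4}-\frac{2Q_0^2}{r^7}+O(\ep),\label{r1}\\
P(0,t)-P(1,t)&=\dot Q_0\Big(\frac1R-\frac1{r_1}\Big)-\frac{Q_0^2}2\Big(\frac1{R^4}-\frac1{r_1^4}\Big)+O\big(\ep(1+|\dot Q_0|)\big).\label{r2}
\end{align}
Both identities may be differentiated once in $t$, with errors $O(\ep(1+|\dot Q_0|+|\ddot Q_0|))$. The left side of \eqref{r2} is $O(\tau^{-1})$, whereas $Q_0^2R^{-4}\asymp\tau^{-6/5}$. This gives the formula for $\dot Q_0$, and then the bound for $P_t(0,t)$. The derivative of \eqref{r2} now gives $|\ddot Q_0|\le C\tau^{-9/5}$. Multiplying \eqref{r2} by $Q_0$, we get $\dot K=Q_0(P(0,t)-P(1,t))+O(\ep)$. This proves \eqref{ray}. Finally, \eqref{Pm} follows from \eqref{r1}, and \eqref{Vj} from \eqref{U}.
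\end{proof}

\begin{lemma}\label{energy}
We have
\begin{align}
|W|+|W_m|+|P_{tt}|+|Y|&\le\tau^{-C-2N/5}&&\text{on }J,\label{low}\\
|P_{tt}|+|p_{tt}|&\le Cr^{-1/2}\tau^{-N/2}&&\text{on }I,\label{ptt}
\end{align}
and
\be\label{en}
\dot E+\frac12D\le-\frac72\int_I\ka_tY^2+\frac C\tau E+\tau^{-0.95N}.
\ee
\end{lemma}

\begin{proof}
By homogeneity, $\pa_t^n\mathcal A[V]$ is a linear combination, with absolute coefficients, of terms
\be\label{terms}
\al V\prod_i\frac{\pa_t^{j_i}V}V,\qquad j_i\ge1,\quad\sum_ij_i=n+2 .
\ee

On $J$, \eqref{H} shows that $v_t,v_{tt},p_t,p_{tt}$ are moderate. Since $Q(2,t)=0$, so are $Q_t$ and $P_m$, and $|Q|\le\tau^{-1}$. Hence
\begin{gather*}
P_{tm}=-\al W+O(\tau^{-C}),\qquad W_m=-vP_{tt}+O(\tau^{-C}),\\
P_{ttm}=-\al w+O\big(\tau^{-C}(1+|W|)\big).
\end{gather*}
Let $X=\sup_J|P_{tt}|$ and $h=\tau^{N/5}$. Average the first relation over intervals of length $h$, and the second over intervals of length $Lh$. This gives
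\begin{align*}
\sup_J|W|&\le\tau^{-C}h^{-1}+ChX,\\
X&\le\tau^{-C}+\frac C{Lh}\sup_J|W|+(Lh)^{1/2}\|P_{ttm}\|_{L^2(J)}.
\end{align*}
Take $L$ to be a large absolute constant and use the third relation. We obtain $X\le\tau^{-C}(h^{-2}+h^{1/2}\tau^{-N/2})$. Together with \eqref{v3}, this proves \eqref{low}.

On $I$, by \eqref{Vj}, the terms \eqref{terms} with $n\le3$ and all $j_i\le3$ are bounded by $\tau^{-C}\al V^{1/3}$. Moreover $\int_I\al V^{2/3}\le C$. Thus $\|\al^{-1/2}P_{ttm}\|_{L^2(I)}\le C\tau^{-N/2}$. Since $\int_m^1\al\le1/r$, this and \eqref{low} bound $P_{tt}$ as claimed. Lemma \ref{ode} and \eqref{relax} then bound $p_{tt}$.

Now differentiate \eqref{lag} three times and $v=\mathsf v(p)$ four times:
\be\label{lin}
\al w_t+\Pi_m=F,\qquad \zeta=\frac{w_m}v-H,\qquad \ka Y_t+w_m=-4\ka_tY+G .
\ee
Here $F$ is an absolute multiple of $\al wQ/V$ plus a sum $F_1$ of terms \eqref{terms} with all $j_i\le3$. The function $H$ is a combination of $v_{ttt}v_t$, $v_{tt}^2$, $v_{tt}v_t^2$ and $v_t^4$ with bounded coefficients, and
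\[
G=-3\ka'p_{tt}^2-6\ka''p_t^2p_{tt}-\ka'''p_t^4 .
\]
Since $r^{-1}$ is bounded in $L^2(I)$, the preceding estimates give
\be\label{src}
\begin{gathered}
\|\al^{-1/2}F_1\|_{L^2}+\|H\|_{L^2}+\|\ka^{-1/2}G\|_{L^2}\le\tau^{-C-2N/5},\\
\|H\|_{L^2(I)}+\|\ka^{-1/2}G\|_{L^2(I)}\le\ep .
\end{gathered}
\ee
The functions $w$ and $\Pi$ are continuous at $m=1$, and $w=0$ at the solid walls. In case (C), $\Pi=-w/V+h_0$ at $m=0$, with $h_0$ moderate. In case (S) put $h_0=0$. Multiplying the first equation in \eqref{lin} by $w$ and the third by $Y$, we find
\[
\dot E+D=-\frac72\int\ka_tY^2+\int\Big(\frac12\al_tw^2+Fw+Hw_m+GY\Big)+h_0w(m_0,t).
\]
Now \eqref{en} follows from $|Q|\le CV/\tau$, \eqref{low}, \eqref{src} and $E\le\tau^{-N}$.
\end{proof}

\subsection{Step 2: The collapse}

We work in case (C), with the data of Lemma \ref{dataC}. They satisfy \eqref{H} strictly, with $\tau(0)=\bt$ and $\dot\tau(0)=-1$. We assume \eqref{H} on $[0,t_1]$ and improve each inequality.

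We have $K=\frac2{25}\dot\tau^2(1-R/r_1)$, so \eqref{ray} gives
\be\label{K}
K=\tfrac2{25}+O(\bt^{1/5}),\qquad \dot\tau=-1+O(\bt^{1/5}).
\ee
By \eqref{Pm}, $g\asymp\tau^{-4/5}$ and $|\dot g|\le C\tau^{-9/5}$. So Lemma \ref{gas} applies with an absolute constant $A$, and it improves the last line of \eqref{H}.

We also get a lower bound at $y=0$. The first term in \eqref{duh} is at least $c\bt^{-3/10}$, by Lemma \ref{dataC}(ii), and the second is positive. If $\tau\le\bt/2$, then $t\ge\tau/2$, and the interval $[t-\tau/2,t]$ contributes at least $c\tau^{-3/10}$ to the second term. Hence
\be\label{P1}
P(1,t)\asymp\tau^{-3/10},\qquad |P_t(1,t)|\le C\tau^{-13/10}.
\ee

\begin{lemma}\label{profile}
On $I$, the functions $p-P$, $p_t-P_t$ and $p_m-P_m$ are negligible, and
\be\label{prof}
p\asymp\frac{\tau^{-4/5}}{r^4}\,(m+\tau^{7/5})(1-m+\tau^{1/2}),\qquad |p_t|\le\frac{Cp}\tau,\qquad |\ka_t|\le\frac{Cs\ka}\tau .
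\ee
In particular $c\tau^{-3/10}\le p\le C\tau^{-6/5}$.
\end{lemma}

\begin{proof}
The first two differences are $\theta$ and $\theta_t$, which are negligible because $1/r$ is moderate. By \eqref{relax}, $f=p_m-P_m$ solves $kf_t+(1+k_t)f=-(kP_m)_t$. It is negligible by Lemma \ref{ode}.

It remains to prove the first two bounds in \eqref{prof} for $P$; the third then follows from \eqref{kappa}. Integrate \eqref{Pm} from $m=0$ if $\xi\le2$, and from $m=1$ if $\xi\ge4$. Using \eqref{ray} and \eqref{P1}, we get respectively
\[
P\asymp\tau^{-1}+\tau^{-4/5}R^{-4}m,\qquad P\asymp\tau^{-3/10}+\tau^{-4/5}(1-m)/r .
\]
This is the claim, since $r\asymp R$ in the first region and $m\asymp r^3$ in the second. For $2\le\xi\le4$, \eqref{Pm} shows that $P$ first increases and then decreases, up to an error $O(\tau^{-1})$. Hence $P\asymp\tau^{-6/5}$ there. The bound for $P_t$ follows by integrating the bound for $P_{mt}$, from $m=0$ if $\xi\le4$ and from $m=1$ otherwise.
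\end{proof}

With \eqref{ptt}, this improves the second line of \eqref{H}. It remains to improve the bound for $E$. From \eqref{en} and \eqref{prof} alone we would get $E\lesssim\tau^{-Cs}$, which is not enough. The next lemma is the key estimate.

\begin{lemma}\label{damp}
We have $E\le\frac12\tau^{-N}$ on $[0,t_1]$.
\end{lemma}

\begin{proof}
We shall use repeatedly the following consequences of \eqref{lin} and \eqref{src}:
\be\label{z}
\|z\|_{L^2(I)}+\|z_t+w_m\|_{L^2(I)}\le\ep,\qquad \|\zeta\|_{L^2(I)}^2\le C(1+D).
\ee

\smallskip
\noindent$(1)$ {\it The multiplier.} Let $\eta=s^{-1/8}$. Choose a smooth nondecreasing function $S$ with $S(\xi)=(\xi-3)/(2\eta)$ for $|\xi-3|\le\eta$ and $|S(\xi)|=1$ for $|\xi-3|\ge2\eta$. Choose a cut-off $0\le\chi\le1$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. On $I$ put
\begin{gather*}
a=\eta\,m(1-m)S(\xi),\qquad b_-=\tau^{7/5},\qquad b_+=s^{-2/3}\tau^{1/2},\\
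\chi_-=\chi(m/b_-),\qquad \chi_+=\chi((1-m)/b_+).
\end{gather*}
We claim that
\be\label{a}
(a\al)_m\ge-3\eta\al,\qquad (a\ka)_m\ge(1-2\chi_--2\chi_+)\ka .
\ee
Indeed, $a_m=\eta(1-2m)S+\eta(1-m)\xi S'\ge-\eta$ and $|a\al_m/\al|=4|a|v/r^3\le2\eta$. This gives the first inequality. For the second, write
\[
\frac{(a\ka)_m}\ka=a_m+\Big(-\frac{p\ka'}\ka\Big)\Big(-\frac{ap_m}p\Big),
\]
and use \eqref{kappa}, \eqref{Pm} and Lemma \ref{profile}. If $|\xi-3|\le\eta$, then $a_m\ge\frac54$ and $-ap_m/p\ge-C\tau^{1/5}$. Otherwise
\[
-\frac{ap_m}p\ge c\eta^2\,\frac m{m+\tau^{7/5}}\,\frac{1-m}{1-m+\tau^{1/2}}\ge0 .
\]
For $b_-\le m\le1-b_+$, this lower bound multiplied by $s$ is at least $cs^{1/12}\ge2$. This proves \eqref{a}.

Let $\mathcal M=\int_Ia\al wz$ and $Z=\int_Ia^2\ka\al w_t^2$. Since $z=\ka\Pi+\ka\zeta$,
\[
\dot{\mathcal M}=\int_Ia\ka\Pi(F-\Pi_m)+\int_Ia\ka\zeta\al w_t+\int_Ia\al wz_t+\int_I(a\al)_twz .
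\]
We integrate by parts, using that $a$ vanishes at both ends of $I$. Recall that $\sqrt\ka$ is negligible and $\ka_m/\ka$ is moderate. By \eqref{z},
\[
\dot{\mathcal M}=\frac12\int_I\big((a\ka)_mY^2+(a\al)_mw^2\big)+O\big(\ep(1+D+Z)\big).
\]
Thus \eqref{a} gives
\be\label{M}
\dot{\mathcal M}\ge\frac12\int_I\ka Y^2-\int_I(\chi_-+\chi_+)\ka Y^2-3\eta E-\ep(1+D+Z).
\ee

\smallskip
\noindent$(2)$ {\it The two edges.} Extend $\chi_\pm$ by zero to $J$, and define on $[0,2]$
\[
\Psi_-=-\int_m^2\chi_-z\,dm',\qquad \Psi_+=\chi\Big(\frac{|m-1|}{2b_+}\Big)\int_0^m\chi_+z\,dm' .
\]
Let $\Psi=\Psi_-+\Psi_+$ and $\mathcal N=\int_0^2\al w\Psi$. The function $\Psi$ is negligible. Its derivative $\Psi_m$ equals $(\chi_-+\chi_+)z$ on $I$ and is negligible on $J$. Hence
\begin{align*}
\dot{\mathcal N}&=(\Pi\Psi)|_{m=0}+\int\Pi\Psi_m+\int(F+\al_tw)\Psi+\int\al w\Psi_t\\
&=\int_I(\chi_-+\chi_+)\ka Y^2+\int\al w\Psi_t+O\big(\ep(1+D)\big).
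\end{align*}
By \eqref{z}, $|\pa_t\Psi_\pm|\le Cb_\pm^{1/2}D^{1/2}+\ep$, and $\Psi_\pm$ is supported in an interval of length at most $6b_\pm$. On the support of $\Psi_-$ we have $\al\le\tau^{-8/5}$ and
\[
|w|\le|w(0,t)|+Cb_-^{1/2}D^{1/2}\le C\tau^{3/5}D^{1/2}.
\]
On the support of $\Psi_+$ we have $\al\le C$ and $|w|\le CE^{1/4}D^{1/4}$, because $w(2,t)=0$. Therefore
\be\label{Nn}
\dot{\mathcal N}\ge\int_I(\chi_-+\chi_+)\ka Y^2-C\tau^{11/10}D-\frac Cs\tau^{3/4}E^{1/4}D^{3/4}-\ep(1+D).
\ee

\smallskip
\noindent$(3)$ {\it The term $Z$.} Multiplying the first equation in \eqref{lin} by $a^2\ka w_t$ gives
\[
Z=\int_Ia^2\ka Fw_t+\int_I(a^2\ka)_m\Pi w_t+\int_Ia^2(z-\ka\zeta)w_{mt}.
\]
Since $|(a^2\ka)_m|\le\tau^{-C}|a|\ka$, the first two integrals are together at most $\frac12Z+\tau^{-C}(\tau^{-N}+D)$. Next, $w_{mt}=\pa_t^5e^{\log v}$ differs from $v\zeta_t$ by a sum of products of at least two time derivatives of $\log v$, of total order five. This sum is at most $\ep(1+D^{1/2})$ in $L^2(I)$. Put
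\[
\mathcal H=\int_Ia^2v\Big(\frac12\ka\zeta^2-z\zeta\Big)=\frac12\int_Ia^2v\ka(\Pi^2-Y^2)\ge-E .
\]
Then
\[
\int_Ia^2v(z-\ka\zeta)\zeta_t=-\dot{\mathcal H}+\frac12\int_I(a^2v\ka)_t\zeta^2-\int_I(a^2vz)_t\zeta\le-\dot{\mathcal H}+C(1+D).
\]
Thus $\dot{\mathcal H}+\frac12Z\le\tau^{-C}(\tau^{-N}+D)$. As $\dot\tau<0$ and $\tau^N\mathcal H\ge-1$, it follows that
\be\label{Hh}
\frac d{dt}(\tau^N\mathcal H)+\frac12\tau^NZ\le\tau D+\tau^{-C}.
\ee

\smallskip
\noindent$(4)$ {\it Conclusion.} By \eqref{prof}, there is an absolute constant $C_1$ such that $7|\ka_t|\le C_1s\ka/\tau$ on $I$. Define
\[
\mathcal F=E-\frac{C_1s}\tau(\mathcal M+\mathcal N)+\tau^N\mathcal H .
\]
Since $\mathcal M$ and $\mathcal N$ are negligible, $\mathcal F\ge E-2$. Also $\mathcal F(0)$ is moderate, by Lemma \ref{dataC}. Combine \eqref{en} with \eqref{M}--\eqref{Hh}. The integrals of $\ka Y^2$ cancel, and the terms containing $Z$ have a good sign. We are left with
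\begin{align*}
\dot{\mathcal F}&\le-\frac14D+C\tau^{-1/4}E^{1/4}D^{3/4}+\frac{C(1+s\eta)}\tau E+2\tau^{-0.95N}\\
&\le Cs^{7/8}\tau^{-N-1}+2\tau^{-0.95N}.
\end{align*}
Integration in time gives $E\le Cs^{7/8}N^{-1}\tau^{-N}+\tau^{-0.95N}$. Since $N=s^{9/10}$, the lemma follows for large $s$.
\end{proof}

All the inequalities in \eqref{H} have now been improved. By Lemma \ref{local}, the solution exists up to a time $T\le2\bt$ at which $\tau$ vanishes.

We record its final state. By \eqref{ray} and \eqref{K}, $K$ tends to a limit $K_*=\frac2{25}+O(\bt^{1/5})$. So $\dot\tau$ has a negative limit, and $(T-t)^{4/5}g(t)$ has a positive limit. On $I$ we have $v\to1$, $V\to m$ and $Q\to0$ uniformly. On $J$, Lemma \ref{gas} shows that $v$ and $Q$ converge uniformly to limits $v_T$ and $Q_T$, and that $P$ converges to a limit $P_T$ for $y>0$. With $d=y$ in the norm,
\be\label{final}
\begin{gathered}
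|v_T-2|+|\pa_mv_T|\le\tfrac18,\qquad \int_Jv_T=2,\qquad Q_T(1)=Q_T(2)=0,\\
\|P_T\|_*\le C',\qquad \pa_mP_T(2)=0,\qquad \lim_{y\downarrow0}y^{3/5}P_T=c_1>0 .
\end{gathered}
\ee
To see the last property, let $t=t_1\uparrow T$ in \eqref{duh}; note that $\nu_*$ converges. By Lemma \ref{gas} and \eqref{ker}, $P_T$ differs by a bounded function from
\[
\int_0^T\Big(\frac{\nu_*}{\pi h}\Big)^{1/2}e^{-y^2/(4\nu_*h)}g(T-h)\,dh .
\]
Substitute $h=y^2h'$ and use dominated convergence.

\subsection{Step 3: Continuation beyond the collapse}

We fix the solution of Step 2, move the origin of time to $T$, and choose a new $\bt$. For small $\de$, consider the solution of problem (S) with the data of Lemma \ref{dataS}. Again \eqref{H} holds strictly at $t=0$, and we assume it on $[0,t_1]$.

By Lemma \ref{rigid}, $g$ and $\dot g$ are negligible. So Lemma \ref{gas} applies with $A=C'$, and it improves the last line of \eqref{H}. From \eqref{duh}, \eqref{ker} and \eqref{Sdata} we get $P(1,t)\ge c'\tau^{-3/10}$.

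On $I$, Lemma \ref{rigid} shows that $P-P(1,t)$ and $P_t-P_t(1,t)$ are negligible. So is $p-P=\theta$. The function $f=p_t-P_t(1,t)$ vanishes at $t=0$, and by \eqref{relax},
\[
kf_t+f=P_t-P_t(1,t)-kP_{tt}(1,t)-k_tp_t .
\]
By \eqref{low} and Lemma \ref{ode}, $f$ is negligible too. Thus on $I$,
\be\label{Sp}
c'\tau^{-3/10}\le p\le C'\tau^{-3/10},\qquad |p_t|\le C'\tau^{-13/10},\qquad |\ka_t|\le C'\ka/\tau .
\ee
With \eqref{ptt}, this improves the second line of \eqref{H}.

\begin{lemma}\label{after}
If $\bt$ is small, then for all small $\de$ we have $E\le\frac12\tau^{-N}$ on $[0,t_1]$.
\end{lemma}

\begin{proof}
We first show that the liquid expands. Let
\[
c_2=c_1(\pi\nu_*)^{-1/2}\int_0^\infty e^{-y^2/(4\nu_*)}y^{-3/5}dy\ge c',
\]
and let $\omega>0$ be small. By \eqref{duh}, \eqref{ker}, \eqref{final} and \eqref{Sdata}, there are $L\ge1$ and $\bt$, independent of $\de$, such that
\[
|t^{3/10}P(1,t)-c_2|\le\omega\qquad\text{for }L\de\le t\le t_1 .
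\]
Indeed, the region $y'\le2\sqrt\de$ contributes at most $C'(\de/t)^{1/5}$ to this difference, and the other errors tend to zero with $t$, uniformly in $\de$. The bound for $\|P\|_*$ controls the $\frac14$-H\"older seminorm of $P_t(1,\cdot)$ at the scale $\tau$. Comparing $P_t$ with a backward difference quotient of step $\omega^{4/5}t$, we obtain
\[
\big|t^{13/10}P_t(1,t)+\tfrac3{10}c_2\big|\le C'\omega^{1/5}\qquad\text{for }t\ge2L\de .
\]
Fix $\omega$ small. Then $p_t\le-p/(4\tau)$ on $I$, and by \eqref{kappa},
\be\label{sign}
\ka_t\ge\frac{s\ka}{4\tau}\qquad\text{on $I$, for }t\ge2L\de .
\ee

For $t\le2L\de$, \eqref{en} and \eqref{Sp} give $\dot E\le C'E/\de+\de^{-0.95N}$. Since $E(0)$ is moderate, $\tau^NE$ tends to zero with $\de$, uniformly on this interval.

For $t\ge2L\de$ we use $\mathcal V=\int_\de^2\al wW$. By \eqref{Vj} and \eqref{low}, $\|\al^{1/2}W\|_{L^2}\le\tau^{-C-2N/5}$. Hence $|\mathcal V|\le\tau^{-C-0.9N}$. Moreover,
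\[
\dot{\mathcal V}=\int\al w^2+\int\Pi W_m+\int(F+\al_tw)W .
\]
The last integral is at most $\tau^{-C-0.9N}$ in absolute value. By \eqref{v3}, \eqref{low}, \eqref{lin} and \eqref{src},
\begin{gather*}
\int_I\Pi W_m=-\int_I\ka Y^2+O\big(\ep(1+D)\big),\\
\Big|\int_J\Pi W_m\Big|+\int_J\ka Y^2\le\tau^{-C-2N/5}\big(D^{1/2}+\tau^{-2N/5}\big).
\end{gather*}
Consequently
\[
\frac N\tau\dot{\mathcal V}\ge\frac{2N}\tau\Big(E-\int_I\ka Y^2\Big)-\frac12D-\tau^{-0.95N}.
\]
Let $\mathcal G=E-N\mathcal V/\tau$, so that $|\mathcal G-E|\le\tau^{-0.92N}$. By \eqref{en} and \eqref{sign},
\[
\dot{\mathcal G}\le-\frac{2N-C}\tau E-\frac{7s/8-2N}\tau\int_I\ka Y^2+3\tau^{-0.95N}\le-\frac N\tau\mathcal G+4\tau^{-0.95N}.
\]
Thus $\frac d{dt}(\tau^N\mathcal G)\le4\tau^{0.05N}$, and the lemma follows.
\end{proof}

The solutions of (S) therefore exist on the common interval $[0,\bt/2]$. We mark them with a superscript $\de$, and extend $P^\de$ and $v^\de$ to $0\le m\le\de$ by their values at $m=\de$. The functions $P^\de$ are bounded by $C't^{-3/10}$. By Lemmas \ref{gas} and \ref{rigid}, they are equicontinuous away from $t=0$. So a subsequence converges, locally uniformly for $t>0$ and in $L^1_tL^\infty_m$. Since $(\log v)_t=p-P$ and $p$ decreases with $v$,
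\[
|\log v^\de-\log v^{\de'}|(m,t)\le|\log v^\de-\log v^{\de'}|(m,0)+\int_0^t|P^\de-P^{\de'}|(m,t')\,dt' .
\]
Hence $v^\de$ converges uniformly. By \eqref{Sp}, the limit satisfies $v>1$ for $t>0$. It follows that $p^\de$, $\theta^\de$ and $Q^\de$ converge locally uniformly for $t>0$.

The limit solves \eqref{lag} on $(0,2)\times(0,\bt/2]$, with $V(0,t)=0$. It inherits the bounds
\be\label{post}
|P|+p+|\theta|+|Q|/V\le C't^{-3/10},
\ee
and $r^2P_m$ is bounded for $t$ away from zero. On $I$ we have $|Q|\le tm$, by \eqref{U}. On $J$ we have $|Q^\de|\le C'$ and $|Q^\de_t|\le C'y^{-8/5}$. So as $t\downarrow0$, the pair $(v,Q)$ converges pointwise and boundedly to the final state of Step 2.

\subsection{Step 4: Global energy balance}

Return to the original time, put $T'=T+\bt/2$, and join the solutions of Steps 2 and 3. Define $\rho=1/v$ and $u=Qx/|x|^3$ at $|x|=r(m,t)$, and fill the cavity as in Section \ref{sec2}.

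On a compact time interval which does not contain $T$, the velocity is Lipschitz, $P$ is Lipschitz in $x$, and $\sup\rho<1$. The density is transported by the flow of $u$, so the continuity equation holds in the renormalized sense. The equation $\rho(u_t+u\cdot\nabla u)+\nabla P=0$ holds almost everywhere, including in the cavity, where both terms vanish. Hence \eqref{ns} holds in distributions on such an interval. Testing with $u$ shows that $\mathcal E+\mathcal D$ is constant there. Since $\Phi$ and the kinetic energy are bounded, $u\in L^2(0,T';H^1_0)$.

For $t<T$, Step 2 gives, in the cavity and in the liquid,
\be\label{ubd}
|u|\le\frac{C\tau^{1/5}}{(R+|x|)^2},\qquad |\nabla u|\le\frac{C\tau^{1/5}}{(R+|x|)^3},\qquad p\le\frac{C\tau^{-4/5}}{R+|x|}.
\ee
In the gas for $t<T$, and everywhere for $t>T$, Lemma \ref{gas} and Step 3 give $|u|\le C'$ and $|\nabla u|+p\le C'|T-t|^{-3/10}$. In particular $p(\rho)\in L^1_{t,x}$. The functions $\rho u$ and $b(\rho)$, for $b\in C([0,1])$, are continuous at $t=T$ with values in $L^1(\Omega)$. All fluxes are integrable in space-time. Therefore \eqref{ns} and the renormalized continuity equation hold across $t=T$.

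The potential energy and the kinetic energy of the gas are continuous at $T$. The kinetic energy of the liquid is zero at $T$ and tends to zero as $t\downarrow T$. For $t<T$, however, it equals
\[
2\pi\int_I\al Q^2dm=4\pi K+O(\ep)\ \longrightarrow\ \mathsf e:=4\pi K_*\qquad\text{as }t\uparrow T .
\]
This proves the identity in \eqref{loss}, and so $(\rho,u)$ is a weak solution. With the $\bt$ of Step 2, both $\mathsf e$ and the initial kinetic energy equal $\frac{8\pi}{25}+O(\bt^{1/5})$. This gives the inequality in \eqref{loss} for small $\bt$.

By \eqref{ubd}, the velocity of the liquid tends to zero away from the origin, and \eqref{atom} follows. The bound for $\|u\|_{L^q}$ in \eqref{rates} also follows from \eqref{ubd}, as does $\|\nabla u\|_{L^3}\le C'|T-t|^{-3/5}$. Interpolation between $L^3$ and $W^{1,3}$ gives the Besov bound. The proof of Theorem \ref{main} is complete. \qed

\appendix
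\section{Construction of the initial data}

We first explain how compatibility conditions of high order are arranged. The condition of order $j$ at a point $m_1\in\{0,1,2\}$ can be met by adding
\be\label{corr}
c_j(m-m_1)^j\chi(|m-m_1|/h_j)
\ee
to $Q(\cdot,0)$ on one side of $m_1$. At $m_1=1$ we use the side of the gas. This does not affect the conditions of lower order. Suppose that the quantities to be matched, and the derivatives of the uncorrected data involved in them, are moderate up to order $6$. For $j=4,5,6$ we take $h_j$ to be a large absolute power of $\tau(0)$. Then \eqref{corr} is moderate in $H^6$, and its effect on $P$ is small in $C^{5/2}$. For $j\ge7$ we let $h_j$ decrease so fast that the sum is smooth and arbitrarily small in $H^7$. The quantities $E(0)$ and $\|\zeta(\cdot,0)\|_{L^2(I)}$ depend continuously on $Q(\cdot,0)\in H^7$, so these last corrections are harmless.

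Below, $\varphi\ge0$ is a fixed nonzero smooth function supported in $\frac14<y<\frac34$.

\begin{lemma}\label{dataC}
For small $\bt$ there are compatible data for {\rm(C)} such that, at $t=0$:
\begin{enumerate}
\item[(i)] $\tau=\bt$, $\dot\tau=-1$, and $E$ is moderate.
\item[(ii)] On $J$, $v$ is a constant $2+O(\bt)$, $|Q|\le C\bt^{1/5}$, and \eqref{gasdata} holds with an absolute $A$. Moreover $P\ge-1$ on $J$, and $P\ge c\bt^{-3/10}$ for $y\le c\sqrt{\bt}$.
\item[(iii)] On $I$, $p\ge c\bt^{-3/10}$ and $|p_t|\le C\bt^{-11/5}$. Moreover $p_m-P_m$ is negligible, while $p_{tt}$ and $\|\zeta\|_{L^2(I)}$ are moderate.
\end{enumerate}
\end{lemma}

\begin{proof}
We start from an incompressible motion. Let $\mathsf V(t)$ be a cubic polynomial with $\mathsf V(0)=\frac13\bt^{6/5}$ and $\mathsf V'(0)=-\frac25\bt^{1/5}$, and put
\[
\mathcal P(m,t)=-\frac{\mathsf V'}{\mathsf V}-\int_0^m\mathcal A[\mathsf V+m']\,dm' .
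\]
Choose $\mathsf V''(0)$ and then $\mathsf V'''(0)$ so that $\mathcal P(1,0)=\bt^{-3/10}$ and $\mathcal P_t(1,0)=0$. The computations in Lemmas \ref{rigid} and \ref{profile} apply to $\mathcal P$ at $t=0$, with $U=0$. They give \eqref{Pm} and
\[
c\bt^{-3/10}\le\mathcal P\le C\bt^{-6/5},\qquad |\mathcal P_t|\le C\bt^{-11/5}.
\]
The number $b=\mathcal P_{tt}(0,0)$ is moderate.

Let $\mathsf P(t)$ be a linear polynomial whose coefficients are within $1$ of $(\mathcal P,\mathcal P_t)(m,0)$ for some $m$. There is a unique quadratic polynomial $\varpi=\varpi[\mathsf P]$ close to $\mathsf P+\frac12bt^2$ such that
\[
\varpi-\pa_t\log\mathsf v(\varpi)=\mathsf P+\tfrac12bt^2\pmod{t^3}.
\]
This follows by contraction. Indeed, by \eqref{kappa}, the Taylor coefficients of $\log\mathsf v(\varpi)$ up to order three are negligible, and so are their derivatives with respect to the coefficients of $\varpi$.

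Now solve the following six ordinary differential equations in $m$, for a cubic polynomial $\hat V(m,\cdot)$ and a linear polynomial $\mathsf P(m,\cdot)$:
\[
\hat V_m=\mathsf v(\varpi[\mathsf P])\pmod{t^4},\qquad \mathsf P_m=-\mathcal A[\hat V]\pmod{t^2}.
\]
At $m=0$ we take $\hat V=\mathsf V$ and $\mathsf P=\mathcal P\pmod{t^2}$. As long as the solution exists, the coefficients of $\hat V-\mathsf V-m$ are negligible. Hence so are those of $\mathsf P-\mathcal P\pmod{t^2}$, and the solution exists on all of $I$.

Take $(V,Q)=(\hat V,\hat V_t)|_{t=0}$ as data on $I$. Compute successively $P,V_{tt},P_t,V_{ttt},P_{tt}$ from \eqref{lag}. At $t=0$ they equal $\mathsf P,\hat V_{tt},\mathsf P_t,\hat V_{ttt},b$. So the conditions of orders $1,3,5$ hold at $m=0$. Also $p_{tt}=\varpi_{tt}$ and $Y=0$, and $p_m-P_m=\theta_m$ is negligible. The function $w$ is determined by $\pa_t^2\mathcal A[V]=-P_{ttm}=0$. Hence $w$ and $w_m$ are moderate, and (iii) follows.

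On $J$ take $v=3-\hat V(1,0)$ and
\[
P=p+\bt^{-3/10}\Gamma(y/\sqrt{\bt})+\varsigma\varphi,\qquad Q=\hat V_t(1,0)+\int_0^yv(p-P)\,dy' .
\]
The conditions of orders $1,2,3$ at $m=1$ prescribe $\Gamma(0)=1+o(1)$, $\Gamma'(0)=O(1)$ and $\Gamma''(0)=o(1)$, by \eqref{Pm} and \eqref{Peq}. Choose $\Gamma\ge0$ with these values, supported in $[0,1]$, and with absolute bounds on its derivatives. Choose $\varsigma=O(\bt^{1/5})$ so that $Q(2)=0$. Then $Q$ vanishes near $m=2$, and all conditions hold there. The remaining conditions are arranged by \eqref{corr}.
\end{proof}

\begin{lemma}\label{dataS}
For small $\de$ there are compatible data for {\rm(S)} such that $p=\de^{-3/10}$ and $Q=0$ on $I$, $E(0)$ is moderate, and \eqref{gasdata} holds with $A=C'$. On $J$ they satisfy $(v,Q)\to(v_T,Q_T)$ uniformly as $\de\to0$, and
\be\label{Sdata}
P\ge c'(y+\sqrt\de)^{-3/5}-C',\qquad |P-P_T|\le1\ \text{ for }y\ge2\sqrt\de .
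\ee
\end{lemma}

\begin{proof}
On $I$ all the time derivatives computed from these data vanish, so all conditions hold at $m=\de$. Extend $v_T$ and $P_T$ by even reflection and mollify them at the scale $\de$. Add a constant to the first function so that $V(2)=3$, and call the results $v$ and $\tilde P$. By \eqref{final}, the constant tends to zero, and $|\tilde P-P_T|\le C'\de^{1/5}$ for $y\ge\sqrt\de$. On $J$ put
\begin{gather*}
P=\chi(y/\sqrt\de)\big(\de^{-3/10}+\varsigma_1y^2\big)+\big(1-\chi(y/\sqrt\de)\big)\tilde P+\varsigma_2\varphi,\\
Q=\int_0^yv(p-P)\,dy' .
\end{gather*}
Choose $\varsigma_1$ so that \eqref{Peq} gives $P_t=0$ at $y=0$. Then $|\varsigma_1|\le C'\de^{-3/5}$. Choose $\varsigma_2$ so that $Q(2)=0$. Then $\varsigma_2\to0$, since $Q_T(2)=0$. We also have $P_m=0$ at both ends of $J$. Thus all conditions of order at most $3$ hold, and the others are arranged by \eqref{corr}. The stated bounds follow from \eqref{final}.
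\end{proof}

\begin{thebibliography}{99}

\bibitem{AKM} S. N. Antontsev, A. V. Kazhikhov and V. N. Monakhov, Boundary Value Problems in Mechanics of Nonhomogeneous Fluids, North-Holland, Amsterdam, 1990.

\bibitem{BV} T. Buckmaster and V. Vicol, Nonuniqueness of weak solutions to the Navier--Stokes equation, Ann. of Math. \textbf{189} (2019), 101--144.

\bibitem{CZZZ} R. Chen, Q. Zhang, Z. Zhang and X. Zheng, Shinbrot type criteria for energy conservation of the compressible Navier--Stokes equations, arXiv:2602.13696.

\bibitem{CLWX} R. M. Chen, Z. Liang, D. Wang and R. Xu, Energy equality in compressible fluids with physical boundaries, SIAM J. Math. Anal. \textbf{52} (2020), 1363--1385.

\bibitem{CCFS} A. Cheskidov, P. Constantin, S. Friedlander and R. Shvydkoy, Energy conservation and Onsager's conjecture for the Euler equations, Nonlinearity \textbf{21} (2008), 1233--1252.

\bibitem{CL} A. Cheskidov and X. Luo, Anomalous dissipation, anomalous work, and energy balance for the Navier--Stokes equations, SIAM J. Math. Anal. \textbf{53} (2021), 3856--3887.

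\bibitem{CP} A. Cheskidov and Q. Peng, Anomalous dissipation at Onsager-critical regularity, arXiv:2512.24568.

\bibitem{FLM} E. Feireisl, Y. Lu and J. M\'alek, On PDE analysis of flows of quasi-incompressible fluids, Z. Angew. Math. Mech. \textbf{96} (2016), 491--508.

\bibitem{FNP} E. Feireisl, A. Novotn\'y and H. Petzeltov\'a, On the existence of globally defined weak solutions to the Navier--Stokes equations, J. Math. Fluid Mech. \textbf{3} (2001), 358--392.

\bibitem{FZ} E. Feireisl and P. Zhang, Quasi-neutral limit for a model of viscous plasma, Arch. Ration. Mech. Anal. \textbf{197} (2010), 271--295.

\bibitem{Ho} D. Hoff, Global solutions of the Navier--Stokes equations for multidimensional compressible flow with discontinuous initial data, J. Differential Equations \textbf{120} (1995), 215--254.

\bibitem{HZ} X. Huang and H. Zhou, Non-uniqueness from the rest state for the compressible Navier--Stokes equations with classical viscosity, arXiv:2612.10536.

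\bibitem{Hu} C. Hunter, On the collapse of an empty cavity in water, J. Fluid Mech. \textbf{8} (1960), 241--263.

\bibitem{LSU} O. A. Lady\v zenskaja, V. A. Solonnikov and N. N. Ural'ceva, Linear and Quasilinear Equations of Parabolic Type, Amer. Math. Soc., Providence, RI, 1968.

\bibitem{LS} T. M. Leslie and R. Shvydkoy, Conditions implying energy equality for weak solutions of the Navier--Stokes equations, SIAM J. Math. Anal. \textbf{50} (2018), 870--890.

\bibitem{JLL} J.-L. Lions, Sur la r\'egularit\'e et l'unicit\'e des solutions turbulentes des \'equations de Navier Stokes, Rend. Sem. Mat. Univ. Padova \textbf{30} (1960), 16--23.

\bibitem{PLL} P.-L. Lions, Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models, Oxford University Press, New York, 1998.

\bibitem{LY} T. Luo and S. Yang, Cavity collapse and kinetic energy concentration in three-dimensional free-boundary Euler flow, arXiv:2610.23605.

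\bibitem{Mo} C. S. Morawetz, The decay of solutions of the exterior initial-boundary value problem for the wave equation, Comm. Pure Appl. Math. \textbf{14} (1961), 561--568.

\bibitem{NNT} Q.-H. Nguyen, P.-T. Nguyen and B. Q. Tang, Energy equalities for compressible Navier--Stokes equations, Nonlinearity \textbf{32} (2019), 4206--4231.

\bibitem{Ray} Lord Rayleigh, On the pressure developed in a liquid during the collapse of a spherical cavity, Philos. Mag. \textbf{34} (1917), 94--98.

\bibitem{Sh} M. Shinbrot, The energy equation for the Navier--Stokes system, SIAM J. Math. Anal. \textbf{5} (1974), 948--954.

\bibitem{YWW} Y. Ye, Y. Wang and W. Wei, Energy equality in the isentropic compressible Navier--Stokes equations allowing vacuum, J. Differential Equations \textbf{338} (2022), 551--571.

\bibitem{Yu} C. Yu, Energy conservation for the weak solutions of the compressible Navier--Stokes equations, Arch. Ration. Mech. Anal. \textbf{225} (2017), 1073--1087.

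\bibitem{Za1} E. I. Zababakhin, The collapse of bubbles in a viscous liquid, J. Appl. Math. Mech. \textbf{24} (1960), 1714--1717.

\bibitem{Za2} E. I. Zababakhin, Cumulation of energy and its limits, Usp. Fiz. Nauk \textbf{85} (1965), 721--726.

\end{thebibliography}
\end{document}
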